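\documentclass[11pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\be}{\mathbf e}
\newcommand{\bG}{\mathbf G}
\newcommand{\sv}{\mathsf v}
\newcommand{\sk}{\mathsf k}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\dv}{div}

\title{Shock formation for dispersive and dissipative perturbations\\ of multidimensional hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
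\maketitle

\begin{abstract}
We prove that shock formation in quasilinear hyperbolic systems survives dispersion and dissipation of every order $\alpha<1$, in any space dimension and without symmetry. The system is assumed to be symmetrizable, with constant multiplicities near one direction and one simple genuinely nonlinear speed. The perturbation may be both nonlocal and nonlinear. When $\alpha<\frac{2k}{2k+1}$, we construct smooth solutions that stay bounded in $C^{1/(2k+1)}$, whose gradient blows up at a single point, and which converge after rescaling to a self-similar solution of the Burgers equation. The blow-up is stable for $\alpha<\frac23$, and stable up to finitely many parameters in general. This extends the theorem of Oh and Pasqualotto from scalar equations on the line to systems on $\R^d$. As applications we obtain shocks for the hypo-viscous compressible Navier--Stokes and MHD equations, the Euler alignment system with pressure, and the Euler--Riesz system.
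\end{abstract}

\section{Introduction}

This article concerns the formation of shocks for systems of the form
\begin{equation}\label{eq:main}
\p_tu+\cN[u]=0,\qquad \cN[u]=\sum_{j=1}^dB^j(u)\p_ju+\cP[u],\qquad u:[0,T)\times\R^d\to\R^n,
\end{equation}
where the differential part is hyperbolic and $\cP$ is a nonlocal operator of order $\alpha<1$. Our chief examples are the compressible Euler equations with a nonlocal force,
\begin{equation}\label{eq:euler}
\p_t\rho+\dv(\rho\sv)=0,\qquad \p_t\sv+\sv\cdot\nabla\sv+\rho^{-1}\nabla p(\rho)+\mathsf f=0 .
\end{equation}
With $|D|=(-\Delta)^{1/2}$, they include the \emph{hypo-viscous Navier--Stokes equations},
\begin{equation}\label{eq:hns}\tag{hNS}
\mathsf f=\rho^{-1}|D|^\alpha\sv,
\end{equation}
the \emph{Euler alignment system},
\begin{equation}\label{eq:ea}\tag{EA}
\mathsf f(x)=\int|h|^{-d-\alpha}\rho(x-h)\big(\sv(x)-\sv(x-h)\big)\,dh,
\end{equation}
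and the \emph{Euler--Riesz system},
\begin{equation}\label{eq:er}\tag{ER}
\mathsf f=\pm\nabla|D|^{\alpha-1}\rho .
\end{equation}
The first two forces are dissipative and the third is dispersive.

For the Burgers equation on the line, Oh and Pasqualotto \cite{OP} showed that dispersion and dissipation of order $\alpha<1$ do not prevent gradient blow-up. Their observation was that flatter shocks tolerate stronger perturbations. At time $\tau$ before the singularity, the $k$-th smooth self-similar solution of the Burgers equation has width $\tau^{1+\frac1{2k}}$. An operator of order $\alpha$ therefore has strength $\tau^{-(1+\frac1{2k})\alpha}$, which is integrable in time exactly when $\alpha<\frac{2k}{2k+1}$. They also raised the question of bringing such perturbations into the geometric theory of multidimensional shocks. We do this here, for general systems and with the same thresholds.

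There are three new difficulties. First, \eqref{eq:main} has no finite speed of propagation, so a solution of finite energy cannot be obtained by truncating a plane wave. Second, waves of the other families cross the steepening front. They see a gradient of size $\tau^{-1}$, so the usual $H^m$ estimate loses a factor $\tau^{-Cm}$ with no useful control on $C$. Third, the geometric theory rests on the regularity of the solution in coordinates adapted to the characteristics. A nonlocal term couples different characteristics, and we cannot expect this regularity to persist.

Our approach is to prove much less than regularity in those coordinates. We show only that each spatial derivative costs slightly more than $\tau^{-\frac1{2k}}$. This follows from an energy estimate that uses no special structure of the system. Since the cost is integrable in time, derivative losses in the pointwise estimates become harmless.

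\subsection{First statement of the main result and discussion}

Let $\Omega\subseteq\R^n$ be an open set containing $0$, the state at infinity. The real matrices $B^j$ are smooth on $\Omega$. We make the following assumptions.

\begin{enumerate}
\item[(H1)] \emph{Hyperbolicity.} There is a smooth positive definite symmetric matrix $S(u)$ such that each $SB^j$ is symmetric. Near $(u,\xi)=(0,e_1)$, the eigenvalues of $\sum\xi_jB^j(u)$ have constant multiplicity. One of them, $\lambda(u,\xi)$, is simple and genuinely nonlinear: its eigenvector $r$ satisfies $r\cdot\nabla_u\lambda\ne0$.

\item[(H2)] \emph{Order $\alpha$.} For some $0<\alpha_0\le\alpha<1$,
\[
\cP[u](x)=\int_{\R^d}K\big(h,u(x),u(x-h)\big)\big(u(x)-u(x-h)\big)\,dh,
\]
where the matrix $K$ satisfies, locally uniformly in $u,\tilde u\in\Omega$,
\[
|\p_h^\beta\p_{u,\tilde u}^\gamma K(h,u,\tilde u)|\le C_{\beta\gamma}|h|^{-|\beta|}\sk(h),\qquad \sk(h):=|h|^{-d-\alpha}+|h|^{-d-\alpha_0}.
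\]

\item[(H3)] \emph{Energy inequality.} For each compact $\Omega'\subset\Omega$ and each $\eta>0$, there are a constant $C$ and a self-adjoint Fourier multiplier $\cR$ on $L^2(\R^d;\R^n)$, of norm at most $\eta$, such that the linearization of $\cN$ obeys
\[
\big\langle\cN'[u]w,(S(u)+\cR)w\big\rangle\ge-C(1+\|\nabla u\|_{L^\infty})\|w\|_{L^2}^2
\]
for all $u,w\in H^\infty$ such that $u$ takes values in $\Omega'$.
\end{enumerate}

Assumption (H3) is what makes the initial value problem well-posed. It holds with $\cR=0$ if $\cP[u]=S(u)^{-1}Lu$ satisfies (H2) and $L$ is a Fourier multiplier with $L+L^*\ge0$. Among our examples, only \eqref{eq:er} needs the correction $\cR$.

\begin{theorem}\label{thm:simple}
Assume \textup{(H1)--(H3)}, and let $k\ge1$ be an integer with $\alpha<\frac{2k}{2k+1}$. There are data in $C_c^\infty(\R^d)$, arbitrarily small in $L^\infty$, for which the solution of \eqref{eq:main} blows up at a finite time $T$. The solution stays bounded in $C^{\frac1{2k+1}}$, and its $C^\sigma$ norm tends to infinity for every $\sigma>\frac1{2k+1}$. Its gradient blows up at exactly one point, at the rate $(T-t)^{-1}$.

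When $k=1$, this behavior persists under all smooth perturbations of the data that are small in a Sobolev space $H^N$. When $k\ge2$, it persists after adjusting $\binom{2k-1+d}{d}-1$ real parameters.
\end{theorem}

Theorem~\ref{thm:main} below specifies the data and identifies the blow-up profile. It also allows large amplitudes. The speed $\lambda$ need not be the fastest or the slowest one.

\begin{corollary}\label{cor}
Let $d\ge1$ and $0<\alpha<1$. Suppose that $p'>0$ and $\rho p''+2p'\ne0$ at some density $\bar\rho>0$. Then each of \eqref{eq:hns}, \eqref{eq:ea} and \eqref{eq:er} has smooth solutions, initially equal to $(\bar\rho,0)$ outside a compact set, whose gradient blows up in finite time while $\rho$, $\rho^{-1}$ and $\sv$ stay bounded. If $\alpha<\frac23$, this happens for an open set of data.
\end{corollary}

The theorem also applies to both the fast and the slow waves of three-dimensional MHD with fractional viscosity and resistivity; see Section~\ref{sec:examples}.

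\begin{remark}[Scope]
The restriction $\alpha<1$ is sharp, because smooth solutions of $\p_tu+u\p_xu+|D|u=0$ are global \cite{DDL,KNS}. For $\alpha\ge\frac23$ we do not obtain an open set of data. The condition $\alpha_0>0$ excludes kernels with nonintegrable tails, such as the Hilbert transform, which \cite{OP} allows. We have not tried to minimize the number of parameters.
\end{remark}

\subsection{Prior works}

\begin{itemize}
\item \textbf{Scalar equations.} Gradient blow-up for the fractal Burgers equation is proved in \cite{ADV,DDL,KNS}, and wave breaking for the Whitham equation in \cite{Hur}. Self-similar descriptions are given in \cite{Yang,CMP,OP}; see \cite{BNR,KKS} for recent related results. The work \cite{OP} is the closest to ours. We take from it the use of flat profiles, the threshold $\frac{2k}{2k+1}$, and the treatment of unstable Taylor coefficients by a topological argument in the manner of \cite{CMM}. Flat profiles were used earlier by Collot--Ghoul--Masmoudi \cite{CGM} for the Burgers equation with transverse viscosity.

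\item \textbf{Systems in one dimension.} John \cite{John} treated general genuinely nonlinear systems, and our pointwise estimate uses his idea that waves of the other families cross the front quickly. Local source terms are treated in \cite{Bar}, and the structure of the first shock in \cite{ACG}. Flat shocks for the Euler equations were constructed in \cite{BI} under azimuthal symmetry, and in \cite{NSV} on the line.

\item \textbf{Systems in several dimensions.} The use of characteristic coordinates goes back to Alinhac \cite{Al99} and Christodoulou \cite{Ch}. Perturbations of simple plane waves were studied in \cite{SHLW,LS}; for the present state of the theory see \cite{AS,KWYY}. Buckmaster--Shkoller--Vicol \cite{BSV} constructed point shocks for the Euler equations in self-similar variables. We follow them in combining a high-order energy estimate with interpolation and transport estimates. All these works concern quasilinear wave equations or the Euler equations, with no nonlocal term.

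\item \textbf{Nonlocal fluid models.} Shocks for the three-dimensional Euler--Poisson system, where the nonlocal term is smoothing, were constructed in \cite{QZ}. For \eqref{eq:er}, breakdown of classical solutions was shown in \cite{CJ} by a virial argument, which does not identify the singularity. For \eqref{eq:hns}, small smooth data give global solutions in various settings; see for instance \cite{LLY}. Without pressure, \eqref{eq:ea} on the circle is globally regular even for $\alpha<1$ \cite{DKRT}. The implosions of \cite{MRRS} are singularities of a different kind, with unbounded density.
\end{itemize}

We know of no result in the literature that constructs a shock for a system in dimension $d\ge2$ with a nonlocal term of positive order.

\subsection{Strategy of the proof}

The data are close to a simple wave of thickness $\ep\ll1$. After rescaling, the solution follows this wave until a time just short of $1$. From then on we use coordinates $(s,z)$ in which the hypersurfaces $\{z_1=\mathrm{const}\}$ are characteristic for $\lambda$. We write $V$ for the solution in these coordinates, $\phi$ for the position of the hypersurfaces, and $\mu=\p_{z_1}\phi$ for the Jacobian. Set $\tau=\mu(s,0)$ and $c=\frac1{2k}$. The shock forms when $\tau$ reaches zero.

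\begin{enumerate}
\item \emph{Geometry.} The bootstrap assumption says that $\p_sV$ and $\p_s^2\phi$ are slightly smaller than $\tau^{-1+c}$. Together with a trapping condition on the Taylor coefficients of $\mu$, it gives $\mu\simeq\tau+|z|^{2k}$ near $z=0$. Thus $\mu$ is essentially constant on boxes of duration $\tau$ and side $\ell$, where $\ell$ is slightly smaller than $\tau^c$.

\item \emph{Energy estimate.} We commute $m$ times with $\tau\p_s$ and $\ell\nabla_z$. Alinhac's good unknown \cite{Al89}, used as in \cite{MR}, avoids a loss of derivatives. It applies to the nonlocal term as well, because it expresses only the covariance of the equation under changes of coordinates. One commutator has size $m/\tau$, and it is offset by the decay of the weight $\tau$ attached to $\p_s$. The energy therefore grows at most like $\tau^{-\Lambda}$, with $\Lambda/m$ as small as we wish.

\item \emph{Pointwise estimate.} The component of $\p_sV$ along $r$ can be read off from the equation. The other components are integrated along curves that cross the front. Interpolation with the energy estimate then improves the bootstrap assumption.

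\item \emph{Topological argument.} The Taylor coefficients of $\mu$ of orders $1,\dots,2k-1$ are controlled by a choice of parameters. When $k=1$ these parameters are translations, so the blow-up is stable.
\end{enumerate}

\subsection{Organization of the paper}

Section~\ref{sec:prel} checks the examples and introduces the coordinates. Section~\ref{sec:main} states the precise theorem and reduces it to a bootstrap lemma and a shooting lemma. Section~\ref{sec:tools} contains estimates for products and for the nonlocal term. The bootstrap lemma is proved in Section~\ref{sec:est}, and the shooting lemma in Section~\ref{sec:shoot}.

\section{Preliminaries}\label{sec:prel}

\subsection{Notation and conventions}

We write $x=(x_1,x')$, $\nabla'=(\p_2,\dots,\p_d)$ and $B'=(B^2,\dots,B^d)$. Increasing $\alpha$ preserves (H2), so we assume $\frac1{2k+1}<\alpha<\frac{2k}{2k+1}$. Set
\begin{equation}\label{eq:exponents}
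c=\frac1{2k},\qquad\delta=\min\Big\{\frac{1-(1+c)\alpha}2,\frac c4\Big\},\qquad\kappa=\frac\delta{4k+2}.
\end{equation}
Four parameters are chosen in the following order: $\eta$ small, $m$ large, $\theta$ small, $\ep_0$ small. Unmarked constants, including those in $\ls$, $\simeq$ and $O(\cdot)$, depend only on the system, on $k$, and on the profile $g$ of Section~\ref{sec:profile}. A subscript $\eta$, $m$ or $\theta$ allows dependence on that parameter and the earlier ones. We write $o(1)$ for a quantity that tends to zero with $\ep_0$ when $\eta,m,\theta$ are fixed, uniformly in everything else.

\subsection{Verification of the hypotheses for the examples}\label{sec:examples}

For \eqref{eq:euler}, take $u=(\rho-\bar\rho,\sv)$ and $S=\operatorname{diag}(p'/\rho,\rho I)$. The eigenvalues are $\sv\cdot\xi$ and $\sv\cdot\xi\pm\sqrt{p'}|\xi|$. The last two are simple, and they are genuinely nonlinear when $\rho p''+2p'\neq0$. The operators $|D|^\alpha$ and $\nabla|D|^{\alpha-1}$ act on differences through kernels homogeneous of degree $-d-\alpha$. So (H1) and (H2) hold.

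To check (H3), write $w=(\dot\rho,\dot\sv)$ and discard terms of size $(1+\|\nabla u\|_{L^\infty})\|w\|_{L^2}^2$. These include the differential part of $\langle\cN'w,Sw\rangle$. They also include every term in which the difference in (H2) falls on $u$ rather than on $w$. With $\cR=0$, what remains for \eqref{eq:hns} and \eqref{eq:ea} is, respectively,
\[
\langle|D|^\alpha\dot\sv,\dot\sv\rangle\ge0,\qquad\frac12\iint|h|^{-d-\alpha}\rho(x)\rho(x-h)|\dot\sv(x)-\dot\sv(x-h)|^2\,dh\,dx\ge0 .
\]
For \eqref{eq:er}, let $M$ be $|D|^{\alpha-1}$ cut off to frequencies so high that $\|M\|\le\eta$, and take $\cR=\operatorname{diag}(\pm M,0)$. Up to sign, what remains is
\[
\langle\nabla|D|^{\alpha-1}\dot\rho,\rho\dot\sv\rangle+\langle\dv(\rho\dot\sv+\dot\rho\sv),M\dot\rho\rangle
=\langle\nabla(|D|^{\alpha-1}-M)\dot\rho,\rho\dot\sv\rangle-\frac12\sum_j\langle[\sv_j,\p_jM]\dot\rho,\dot\rho\rangle .
\]
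The operator $\nabla(|D|^{\alpha-1}-M)$ is bounded. The commutator $[\sv_j,\p_j|D|^{\alpha-1}]$ has kernel bounded by the integrable function $C|h|^{-d-\alpha}\min\{1,|h|\|\nabla\sv\|_{L^\infty}\}$. Thus (H3) holds, and Corollary~\ref{cor} will follow from Theorem~\ref{thm:main}.

For MHD, take $d=3$ and $p=\rho^\gamma$ with $\gamma\ge1$. The magnetic field $\mathsf b$ enters through
\[
\mathsf f=\rho^{-1}(\mathsf b\times\operatorname{curl}\mathsf b+|D|^\alpha\sv),\qquad
\p_t\mathsf b+\sv\cdot\nabla\mathsf b-\mathsf b\cdot\nabla\sv+\mathsf b\dv\sv+|D|^\alpha\mathsf b=0 .
\]
Here $S=\operatorname{diag}(p'/\rho,\rho I,I)$, and (H2) and (H3) hold as for \eqref{eq:hns}. Suppose that the constant background field is neither parallel nor orthogonal to $e_1$. It is then classical that the seven speeds are simple and that the fast and slow ones are genuinely nonlinear. The constraint $\dv\mathsf b=0$ is propagated by the equation, and Remark~\ref{rem:div} shows how to impose it initially.

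\subsection{Rescaling and the basic energy estimate}

Normalize $r(u)=r(u,e_1)$ by $r\cdot\nabla_u\lambda=1$. Let $\Gamma:J\to\Omega$ be the integral curve of $r$ with $\Gamma(0)=0$. Here $J$ is any compact interval, with $0$ in its interior, such that the conditions in (H1) hold near each point $(\Gamma(\sigma),e_1)$. Then $\lambda(\Gamma(\sigma),e_1)=\lambda_0+\sigma$, where $\lambda_0=\lambda(0,e_1)$.

Let $\be$ be the first basis vector of $\R^n$. Flowing a small transversal disc along $r$ gives a diffeomorphism $\Psi$, defined near the closure of a bounded convex neighborhood $\mathcal O$ of $J\be$, such that
\[
\Psi(\sigma\be)=\Gamma(\sigma),\qquad\Psi'(v)\be=r(\Psi(v)).
\]
The substitution $u=\Psi(v)$ preserves the form of \eqref{eq:main} and (H2), because $\Psi(v)-\Psi(\tilde v)$ is a smooth matrix times $v-\tilde v$. We keep the names $B^j$, $K$ and $\lambda$ for the new coefficients. For $0<\ep\le1$, set
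\[
s=t/\ep,\qquad y=(x_1/\ep,x'),\qquad u(t,x)=\Psi(v(s,y)).
\]
The equation becomes
\begin{equation}\label{eq:v}
\p_sv+\cN_\ep[v]=0,\qquad\cN_\ep[v]=B^1(v)\p_1v+\ep B'(v)\cdot\nabla'v+\cP_\ep[v],
\end{equation}
where, with $\hat h=(h_1,\ep h')$ and $\Delta_hf(y)=f(y)-f(y-\hat h)$,
\[
\cP_\ep[v](y)=\int K_\ep\big(h,v(y),v(y-\hat h)\big)\Delta_hv(y)\,dh,\qquad K_\ep(h,\cdot,\cdot)=\ep^{d+1}K(\ep h,\cdot,\cdot).
\]
The kernel $K_\ep$ obeys the bounds in (H2) with an extra factor $\ep^{1-\alpha}$. From now on $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(dy)$.

\begin{lemma}\label{lem:lin}
For small $\eta$ there is a self-adjoint operator $\cS=\cS[v]$, within $O(\eta)$ in operator norm of multiplication by a uniformly positive matrix, with the following property. If $v\in C^\infty_sH^\infty_y$ solves \eqref{eq:v} with values in $\mathcal O$, and $W\in C^1_sH^\infty_y$ solves $\p_sW+\cN_\ep'[v]W=f$, then
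\[
\frac d{ds}\langle\cS W,W\rangle\le C_\eta(1+\|\nabla_yv\|_{L^\infty})\|W\|^2+2\langle\cS W,f\rangle .
\]
\end{lemma}

\begin{proof}
Take $\cS=\Psi'(v)^T(S(\Psi(v))+\cR)\Psi'(v)$, with $\cR$ written in the variable $y$. The function $w=\Psi'(v)W$ solves $\p_sw+\ep\cN'[u]w=\Psi'(v)f$. Apply (H3), using $\ep|\nabla_xu|+|\p_su|\ls1+\|\nabla_yv\|_{L^\infty}$.
\end{proof}

The usual local theory of symmetric hyperbolic systems \cite{Maj} now applies. Indeed, write $\Delta_h$ as an integral of the gradient when $|h|\le1$. The Moser inequalities then give
\[
\|\p_y^\gamma\cN_\ep[v]-\cN_\ep'[v]\p_y^\gamma v\|\le C_\gamma(\|\nabla_yv\|_{L^\infty})\|v\|_{H^{|\gamma|}},
\]
so Lemma~\ref{lem:lin} propagates every Sobolev norm. The formula $\cN_\ep[v]-\cN_\ep[\bar v]=\int_0^1\cN_\ep'[\bar v+\sigma(v-\bar v)](v-\bar v)\,d\sigma$ and (H3) give an $L^2$ estimate for differences, with constants depending on the $H^{d+2}$ norms. Both estimates are uniform in $\ep$. By parabolic regularization, $H^\infty$ data have a unique $H^\infty$ solution, which depends continuously on the data. It continues as long as $\nabla_yv$ is bounded and $v$ stays in a compact subset of $\mathcal O$.

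\subsection{Derivation of the equations in characteristic variables}

For small $\nu\in\R^{d-1}$, abbreviate $\lambda(v,(1,-\nu))$ to $\lambda(v,\nu)$. Define $\phi(s,z)$ by the eikonal equation
\begin{equation}\label{eq:phi}
\p_s\phi=\lambda(V,\nu),\qquad\phi(0,z)=z_1,
\end{equation}
where
\[
X(s,z)=(\phi(s,z),z'),\qquad V(s,z)=v(s,X(s,z)),\qquad\nu=\ep\nabla'\phi .
\]
Put
\[
\mu=\p_1\phi,\qquad\psi=\phi-z_1-\lambda_0s,\qquad Y=(V,\nu).
\]
While $\mu$ is bounded below, we use $y=X(s,z)$ to identify functions of $y$ with functions of $z$. Then $dy=\mu\,dz$. Unmarked derivatives of $V$, $\phi$ and $\mu$ are taken in $(s,z)$.

By the chain rule, $\mu(\p_sv+\cN_\ep[v])$ equals
\begin{equation}\label{eq:G}
\mathcal G(V,\phi):=\mu\big(\p_sV+\ep B'(V)\cdot\nabla'V+F\big)+\big(B^1(V)-\nu\cdot B'(V)-\p_s\phi\big)\p_1V,
\end{equation}
where $F=\cP_\ep[v]\circ X$. The substitution $X(z)-\hat h=X(z-\zeta)$ gives
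\begin{equation}\label{eq:F}
F=\ep^{1-d}\int K_\ep\Big(\big(\phi(z)-\phi(z-\zeta),\zeta'/\ep\big),V(z),V(z-\zeta)\Big)\big(V(z)-V(z-\zeta)\big)\mu(z-\zeta)\,d\zeta .
\end{equation}
These identities hold whether or not $v$ and $\phi$ solve their equations. When they do, we have
\begin{equation}\label{eq:V}
\mu\big(\p_sV+\ep B'\cdot\nabla'V+F\big)+A(Y)\p_1V=0,\qquad A(Y):=B^1(V)-\nu\cdot B'(V)-\lambda(V,\nu).
\end{equation}
The matrix $A$ has a one-dimensional kernel. By our choice of $\Psi$,
\begin{equation}\label{eq:Ae}
A(V,0)\be=0\quad\text{for all }V\in\mathcal O.
\end{equation}

\subsection{Definition of the profile}\label{sec:profile}

A \emph{profile of order $k$} is a function $g\in C_c^\infty(\R^d)$, with values in the interior of $J$, such that
\begin{equation}\label{eq:profile}
1+\p_1g(z)\simeq\min\{|z|,1\}^{2k}.
\end{equation}
Fix a radial nonincreasing cutoff $\chi$ equal to $1$ near $0$. Then $-z_1\chi(z)e^{-|z|^{2k}}$ satisfies \eqref{eq:profile}. So do its rescalings $\sigma g(z/\sigma)$, which have arbitrarily small amplitude.

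We embed $g$ in a family $g_a$ with small parameters $a=(a_\beta)_{1\le|\beta|\le2k-1}$. If $k\ge2$, set
\[
g_a=g+\chi\sum_\beta a_\beta\frac{z^{\beta+e_1}}{(\beta+e_1)!}.
\]
If $k=1$, the Hessian of $\p_1g$ at $0$ is invertible. We then set $g_a=g(\cdot+z_a)$, where $z_a$ is the small solution of $\nabla\p_1g(z_a)=a$. In both cases $g_a$ is smooth in $a$, $g_0=g$, and
\begin{equation}\label{eq:family}
\p^\beta\p_1g_a(0)=a_\beta\quad(1\le|\beta|\le2k-1),\qquad\p_1g_a(0)=-1+O(|a|^{2k}).
\end{equation}
The parameters range over the box
\[
\cA=\{a:|a_\beta|\le2\theta^{p_\beta}\},\qquad p_\beta=1-c|\beta|+\tfrac\delta4\ \ge\ c+\tfrac\delta4 .
\]

\section{Precise formulation of the main theorem and reduction to the bootstrap lemma}\label{sec:main}

\subsection{Initial data and the main theorem}

\begin{theorem}\label{thm:main}
Assume \textup{(H1)--(H3)} and $\alpha<\frac{2k}{2k+1}$, and let $g$ be a profile of order $k$. There exist $N$, $\theta$ and $\ep_0$ with the following property. Let $0<\ep\le\ep_0$, and let $a\mapsto\tilde u_a\in H^\infty$ be continuous on $\cA$ with $\|\tilde u_a\|_{H^N}\le\ep_0$. Consider the data
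\begin{equation}\label{eq:data}
u(0,x)=\big(\Gamma(g_a)+\tilde u_a\big)(x_1/\ep,x').
\end{equation}
If $k=1$, take $a=0$. If $k\ge2$, take a suitable $a\in\cA$. Then the solution is smooth on $[0,T)$ for some $T\in(\ep/2,2\ep)$, and its values stay in a compact subset of $\Omega$. Moreover, with constants that may depend on $\ep$, the following statements hold.
\begin{enumerate}
\item The solution is bounded in $C^{\frac1{2k+1}}(\R^d)$ on $[0,T)$. For $\frac1{2k+1}<\sigma\le1$,
\[
\sup_{x\ne\tilde x}\frac{|u(t,x)-u(t,\tilde x)|}{|x-\tilde x|^\sigma}\simeq(T-t)^{-\frac{2k+1}{2k}(\sigma-\frac1{2k+1})}\quad\text{as }t\to T.
\]
\item There is a point $x_*$ such that $\nabla u$ is bounded on $[0,T)$ outside each neighborhood of $x_*$.
\item There are functions $\tau(t)\simeq T-t$ and $\varphi(t,x')$, a vector $r_*\neq0$, and a homogeneous polynomial $P(z)\simeq|z|^{2k}$ such that, with $x'=x_*'+\tau^c\xi'$,
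\[
\tau^{-c}\Big(u\big(t,\varphi(t,x')+\ep\tau^{1+c}\xi_1,x'\big)-u\big(t,\varphi(t,x'),x'\big)\Big)\longrightarrow U(\xi)\,r_*
\]
locally uniformly in $\xi$ as $t\to T$. Here $U$ is defined by $\xi_1=-U+\int_0^{-U}P(\sigma,\xi')\,d\sigma$.
\end{enumerate}
\end{theorem}

The function $U$ is a smooth self-similar profile of the Burgers equation: it solves
\[
-cU+((1+c)\xi_1+U)\p_1U+c\,\xi'\cdot\nabla'U=0 .
\]
For $d=1$ it is the profile used in \cite{OP}. Theorem~\ref{thm:simple} follows by taking $g$ of small amplitude and $\tilde u_a$ independent of $a$.

\begin{remark}\label{rem:div}
In MHD, $\mathsf b_1$ is constant along $\Gamma$. The Leray projection therefore changes the magnetic part of $\Gamma(g_a)$ by a multiplier with symbol $O(\ep|\xi'|/(|\xi_1|+\ep|\xi'|))$, applied to its transverse components. By dominated convergence, this change tends to zero in $H^N$ as $\ep\to0$, uniformly on $\cA$. Taking it as $\tilde u_a$ gives divergence-free data.
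\end{remark}

\subsection{The solution before the bootstrap begins}

\begin{lemma}\label{lem:layer}
Let $N$ be large in terms of $m$ and $d$. For every $a\in\cA$, the solution $(V,\phi)$ with data \eqref{eq:data} exists on $[0,1-\theta/2]$, with $\mu\gtrsim\theta$. On this interval,
\[
V=g_a\be+o(1),\qquad\phi=z_1+s(\lambda_0+g_a)+o(1)\qquad\text{in }C^m_{s,z},
\]
and the derivatives of $(V,\psi)$ of order at most $m$ are bounded in $L^2$ by $C_\theta$.
\end{lemma}

\begin{proof}
We first check that $1+\p_1g_a\ge-\theta/4$. This is clear for $k=1$. For $k\ge2$, Young's inequality gives $|a_\beta z^\beta|\ls\theta^{\delta/4}(\theta+|z|^{2k})$. Together with \eqref{eq:profile}, this proves the claim near $0$. Away from $0$ it holds because $a$ is small.

Hence $\bar\phi=z_1+s(\lambda_0+g_a)$ satisfies $\p_1\bar\phi\ge\theta/4$ for $s\le1-\theta/2$. The formula $\bar v(s,\bar\phi,z')=g_a(z)\be$ then defines a smooth solution of $\p_s\bar v+B^1(\bar v)\p_1\bar v=0$. It solves \eqref{eq:v} up to an error of order $\ep^{1-\alpha}$ in every Sobolev space.

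As long as $v$ is close to $\bar v$ in $W^{1,\infty}$, the estimates following Lemma~\ref{lem:lin} give $\|v\|_{H^N}\le C_\theta$ and $\|v-\bar v\|=o(1)$. By interpolation, $v-\bar v=o(1)$ in $H^{N-1}$. A continuity argument extends this to the whole interval, and the equation gives convergence of the time derivatives.

Finally, solve the scalar equation \eqref{eq:phi} by characteristics. The characteristic system converges, with as many derivatives as we need, to that of $\p_s\bar\phi=\lambda(\bar v(s,\bar\phi,z'),0)$, whose base curves are the lines $z=\mathrm{const}$. This proves the existence and convergence of $\phi$, and hence of $V$. The $L^2$ bounds follow from those for $v$ and the energy estimate for \eqref{eq:phi}.
\end{proof}

\subsection{Main bootstrap and shooting lemmas}

Set $s_0=1-\theta$ and
\[
\tau(s)=\mu(s,0),\qquad\ell=\tau^{c+\kappa},\qquad w_\beta(s)=\tau^{-p_\beta}\p_z^\beta\mu(s,0)\quad(1\le|\beta|\le2k-1).
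\]
By Lemma~\ref{lem:layer} and \eqref{eq:family},
\begin{equation}\label{eq:ini}
\tau(s_0)=\theta\big(1+O(\theta^{\delta/2})\big),\qquad w_\beta(s_0)=\theta^{-p_\beta}a_\beta+O(\theta^{\delta/2}).
\end{equation}
For a space-time multi-index $\gamma=(\gamma_0,\dots,\gamma_d)$, with $\p_0=\p_s$, define
\[
Z^\gamma=\omega_\gamma\p^\gamma,\qquad\omega_\gamma=\tau^{\gamma_0}\ell^{|\gamma|-\gamma_0}.
\]
The weights stand outside the derivatives, so the Leibniz rule holds for $Z^\gamma$. We write $Z^jf$ for the collection of all $Z^\gamma f$ with $|\gamma|=j$, and $Zf=Z^1f$.

\begin{lemma}[Main bootstrap lemma]\label{lem:boot}
The parameters can be chosen so that the following holds for each $a\in\cA$. Suppose that $(V,\phi)$ exists on $[0,s_1]$ with $\inf\mu>0$, and that on $[s_0,s_1]$
\begin{align}
|Z^\gamma\p_sV|+|Z^\gamma\p_s^2\phi|&\le\tau^{-1+c+\delta}\qquad(|\gamma|\le2k+1),\tag{B}\label{B}\\
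\max_\beta|w_\beta|&\le1.\tag{T}\label{T}
\end{align}
Then \eqref{B} holds on $[s_0,s_1]$ with an extra factor $\frac12$ on the right.
\end{lemma}

\begin{lemma}[Shooting lemma]\label{lem:shoot}
There are $a\in\cA$ and $s_*>s_0$ such that the solution exists and satisfies \eqref{B} and \eqref{T} on $[s_0,s_*)$, and $\tau(s)\to0$ as $s\to s_*$.
\end{lemma}

\subsection{Consequences of the bootstrap assumptions}

\begin{lemma}\label{lem:geom}
Under the hypotheses of Lemma~\ref{lem:boot}, the following estimates hold on $[s_0,s_1]$:
\begin{gather}
|\dot\tau+1|+\|V-g\be\|_{C^1}+\|\nabla\p_s\phi-\nabla g\|_{L^\infty}+\|\nabla\phi-\nabla(z_1+g)\|_{C^{2k}}\ls\theta^{\delta/2},\label{eq:close}\\
\mu\simeq\tau+\min\{|z|,1\}^{2k},\qquad-\frac{\p_s\mu}\mu\le\frac{1+C\theta^{\delta/4}}\tau,\label{eq:mu}\\
|ZV|+|Z\nabla'\phi|\ls\ell,\qquad|Z\mu|\ls\mu,\label{eq:first}\\
\ell^{-1}|Z^2V|+\mu^{-1}|Z^2\mu|+\mu^{-1}\ell|\nabla\mu|\ls\tau^\kappa,\label{eq:second}\\
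|v(s,y)-v(s,\tilde y)|\ls\min\big\{\tau^{-1}|y-\tilde y|,\ |y-\tilde y|^{\frac1{2k+1}},\ 1\big\}.\label{eq:holder}
\end{gather}
\end{lemma}

\begin{proof}
Since $(2k+1)\kappa=\delta/2$, assumption \eqref{B} gives
\begin{equation}\label{eq:q}
|\nabla^j\p_sV|+|\nabla^j\p_s^2\phi|\ls\tau^{-1-(j-1)c+\delta/2}\qquad(0\le j\le2k+1).
\end{equation}
In particular $|\ddot\tau|\ls\tau^{-1+\delta/2}$. As long as $\dot\tau\le-\frac12$, integration gives $\dot\tau=-1+O(\theta^{\delta/2})$. By continuity this holds on all of $[s_0,s_1]$.

We may therefore integrate \eqref{eq:q} in time, starting from Lemma~\ref{lem:layer} and using $|a|\ls\theta^c$. The cases $j\le1$ give the bounds for $V$ and $\nabla\p_s\phi$ in \eqref{eq:close}. The other cases give
\begin{equation}\label{eq:once}
|\nabla^jV|+|\nabla^j\p_s\phi|\ls\tau^{-(j-1)c+\delta/2}\qquad(2\le j\le2k+1).
\end{equation}
The right side is at most $\tau^{-1+\delta/2}$, so one more integration completes the proof of \eqref{eq:close}.

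By \eqref{eq:profile}, the function $1+\p_1g$ vanishes to order $2k$ at $0$. Apply Taylor's formula to $\mu-1-\p_1g$ on $\{|z|\le1\}$. The remainder is $O(\theta^{\delta/2}|z|^{2k})$ by \eqref{eq:close}. The terms of degree $1$ to $2k-1$ are $O(\theta^{\delta/4}(\tau+|z|^{2k}))$ by \eqref{T}. Therefore
\[
\mu=\big(1+O(\theta^{\delta/4})\big)(\tau+1+\p_1g).
\]
For $|z|\ge1$ this formula follows directly from \eqref{eq:close}. Since $-\p_s\mu\le1+C\theta^{\delta/2}$, we obtain \eqref{eq:mu}. Taylor's formula also gives
\[
|\nabla^j\mu|\ls\mu^{1-jc}\ls\mu\tau^{-jc}\qquad(j=1,2).
\]
This bounds the purely spatial derivatives of $\mu$ in \eqref{eq:first} and \eqref{eq:second}. The remaining terms there are bounded by \eqref{eq:close}, \eqref{eq:q} and \eqref{eq:once}, using $\mu\gtrsim\tau$, $\tau\le\ell$ and $2\kappa\le\delta/2$.

Since $\nabla'\phi$ is bounded, every function $f$ satisfies
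\begin{equation}\label{eq:grad}
|\nabla_yf|\ls\mu^{-1}|\p_1f|+|\nabla'f| .
\end{equation}
Thus $|\nabla_yv|\ls\mu^{-1}\ls\tau^{-1}$. Integrating $\mu\gtrsim\min\{|z_1|,1\}^{2k}$ in $z_1$ shows that $|z-\tilde z|\ls|y-\tilde y|^{1/(2k+1)}$ when $|y-\tilde y|\le1$. As $V$ is bounded in $C^1$, \eqref{eq:holder} follows.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Lemmas~\ref{lem:boot} and \ref{lem:shoot}]
If $k=1$, replace $\tilde u_a$ by $\tilde u_0(\cdot+z_a)$. All the data \eqref{eq:data} are then translates of the datum with $a=0$. In every case it therefore suffices to treat the parameter $a$ given by Lemma~\ref{lem:shoot}. Put $T=\ep s_*$. By \eqref{eq:close}, we have $\tau\simeq s_*-s$ and $s_*=1+O(\theta)$, and $V$ stays in a compact subset of $\mathcal O$.

The upper bounds in part 1 follow from \eqref{eq:holder}. For the lower bounds, compare the points $z=0$ and $z=\tau^ce_1$. By \eqref{eq:close} and \eqref{eq:mu}, the values of $V$ at these points differ by $\simeq\tau^c$, and their images under $X$ are at distance $\simeq\tau^{1+c}$.

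For part 2, note that $X(s,0)$ converges as $s\to s_*$. Moreover $|X(s,z)-X(s,0)|\ls|z|$ and $|\nabla_yv|\ls\min\{|z|,1\}^{-2k}$.

For part 3, \eqref{eq:q} and \eqref{eq:once} show that $V\to V_*$ in $C^1$ and $\mu\to\mu_*$ in $C^{2k}$. Let $P$ be the term of degree $2k$ in the Taylor expansion of $\mu_*$ at $0$. By \eqref{eq:mu}, $P\simeq|z|^{2k}$. By \eqref{T}, $\tau^{-1}\mu(s,\tau^c\zeta)\to1+P(\zeta)$ locally uniformly. Hence, locally uniformly in $\zeta$,
\begin{align*}
\tau^{-1-c}\big(\phi(s,\tau^c\zeta)-\phi(s,0,\tau^c\zeta')\big)&\to\zeta_1+\int_0^{\zeta_1}P(\sigma,\zeta')\,d\sigma,\\
\tau^{-c}\big(V(s,\tau^c\zeta)-V(s,0,\tau^c\zeta')\big)&\to\zeta_1\p_1V_*(0).
\end{align*}
Inverting the first map in $\zeta_1$ proves part 3, with $\varphi=\ep\phi(s,0,x')$ and $r_*=-\Psi'(V_*(0))\p_1V_*(0)$. This vector is nonzero by \eqref{eq:close}.
\end{proof}

\section{Lemmas on products and on the nonlocal term}\label{sec:tools}

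In Sections~\ref{sec:tools} and \ref{sec:est} we assume the hypotheses of Lemma~\ref{lem:boot}. If $s_1\le s_0+\theta/4$, its conclusion follows from Lemma~\ref{lem:layer}. We therefore assume $s_1\ge s_0+\theta/4$.

A \emph{slab} is a set $I\times\R^d$, where $I\subseteq[s_0,s_1]$ is an interval over which $\tau$ decreases by a factor between $\frac87$ and $2$. Thus $|I|\simeq\tau$ on $I$. For every $s\in[s_0+\theta/4,s_1]$, the set $[s_0,s]\times\R^d$ can be partitioned into slabs. We write $\|\cdot\|_I$ for the norm of $L^2(I\times\R^d;ds\,dy)$ and set
\[
\cE_I=\|V\|_I+\|Z^mV\|_I+\|\mu^{-1}\psi\|_I+\|\mu^{-1}Z^m\psi\|_I .
\]
Define $G_0=\ell^{-1}|ZV|$ and, for $1\le j\le m-1$,
\[
G_j=\ell^{-1}|Z^{j+1}V|+\mu^{-1}|Z^j\mu|+\Big(1+\frac\tau{\mu\ell}\Big)|Z^j\nabla'\phi| .
\]
For $j\ge1$, in the ranges where the right sides are defined,
\begin{equation}\label{eq:dict}
|Z^jV|\le\ell G_{j-1},\qquad|Z^j\nu|\le\ep G_j,\qquad\mu^{-1}|Z^j\nu|\le\ep\frac\ell\tau G_j .
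\end{equation}

\begin{lemma}\label{lem:prod}
Let $q\ge1$, $0\le j_i\le m-1$ and $j_1+\dots+j_q\le m$. Then
\begin{equation}\label{eq:prod}
\|G_{j_1}\cdots G_{j_q}\|_I\ls_m\ell^{-1}\cE_I .
\end{equation}
The same bound holds if each factor is translated in $y$ by a constant vector. Furthermore, if $i,j\ge2$ and $i+j=m+1$, then
\begin{equation}\label{eq:gain}
\big\|\big(\mu^{-1}|Z^i\mu|+\ell^{-1}|Z^iV|\big)|Z^jV|\big\|_I\ls_m\tau^\kappa\cE_I .
\end{equation}
\end{lemma}

\begin{proof}
Tile the slab by boxes $Q=I\times(\text{a cube of side}\simeq\ell)$. By \eqref{eq:first}, $\mu$ is comparable to a constant on each box, and so are $\tau$ and $\ell$. Freeze these weights and rescale $Q$ to the unit cube. The operators $Z$ become ordinary derivatives. The inequalities used below are unchanged when the measure is multiplied by a constant, so we may keep the measure $\mu\,ds\,dz$.

Let $\cE_Q$ be defined like $\cE_I$, with integrals over $Q$. It controls the full $H^m(Q)$ norms of $V$ and $\mu^{-1}\psi$, and $\sum_Q\cE_Q^2\ls\cE_I^2$. With the weights frozen, put
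\[
f=\Big(\ell^{-1}ZV,\ \ell^{-1}Z^2V,\ \mu^{-1}Z\mu,\ \big(1+\tfrac\tau{\mu\ell}\big)Z\nabla'\phi\Big).
\]
Lemma~\ref{lem:geom} gives $|f|\ls1$. We also have $1+\frac\tau{\mu\ell}\ls\mu^{-1}$, and $|Z^j\nabla\phi|\ls_m\ell^{-1}|Z^{j+1}\psi|$ for $j\ge1$. Hence $\|f\|_{H^{m-2}(Q)}\ls_m\ell^{-1}\cE_Q$. The Gagliardo--Nirenberg inequality on the unit cube states that
\[
\|Z^if\|_{L^p(Q)}^p\ls_m\|f\|_{L^\infty(Q)}^{p-2}\|f\|_{H^{m-2}(Q)}^2\qquad\text{if }\ \frac i{2(m-2)}\le\frac1p\le\frac12 .
\]
Summing over the boxes, we obtain
\[
\|G_j\|_{L^p(I\times\R^d)}\ls_m(\ell^{-1}\cE_I)^{2/p}\qquad\text{if }\ \frac{(j-1)_+}{2(m-2)}\le\frac1p\le\frac12 .
\]
Our hypotheses imply $\sum(j_i-1)_+\le m-2$. We can therefore choose such exponents $p_i$ with $\sum1/p_i=1/2$. H\"older's inequality proves \eqref{eq:prod}, with or without translations.

For \eqref{eq:gain}, let $f_1$ be $\mu^{-1}Z^2\mu$ or $\ell^{-1}Z^2V$, and let $f_2=\ell^{-1}Z^2V$. On each box use the Moser inequality
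\[
\|Z^{i-2}f_1\,Z^{j-2}f_2\|_{L^2}\ls_m\|f_1\|_{L^\infty}\|f_2\|_{H^{m-3}}+\|f_2\|_{L^\infty}\|f_1\|_{H^{m-3}}.
\]
Both supremum norms are $O(\tau^\kappa)$ by \eqref{eq:second}. Square and sum over the boxes.
\end{proof}

We next differentiate \eqref{eq:F}. On a compact time interval, every derivative of the integrand in $(s,z)$ is bounded by a multiple of $\sk(\zeta)\min\{|\zeta|,1\}$. We may thus differentiate under the integral and then return to the variable $h$.

Let $H$ be a smooth function. Each term in the resulting expansion of $\mu^{-1}Z^\gamma(\mu H(Y)F)$, or of $Z^\gamma F$, is bounded by a multiple of
\begin{equation}\label{eq:terms}
\ep^{1-\alpha}\int\sk(h)\,|T_1|\cdots|T_q|\,|\Delta_hZ^{j_0}V|\,dh,\qquad j_0+j_1+\dots+j_q=|\gamma| .
\end{equation}
Here $q\ge0$ and $j_1,\dots,j_q\ge1$. Each $T_i$ is of one of two kinds:
\begin{itemize}
\item $\mu^{-1}Z^{j_i}\mu$ or $Z^{j_i}Y$, evaluated at $y$ or at $y-\hat h$;
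\item $|h|^{-1}\Delta_hZ^{j_i}\phi$, which arises when $K_\ep$ is differentiated in $h_1$.
\end{itemize}

\begin{lemma}\label{lem:nonlocal}
We have
\begin{equation}\label{eq:Fsup}
|F|+\tau|\p_sF|\ls\ep^{1-\alpha}\tau^{-1+c+2\delta}.
\end{equation}
If $1\le|\gamma|\le m$ and $j_0,\dots,j_q\le m-1$, then the $\|\cdot\|_I$ norm of \eqref{eq:terms} is at most $C_m\tau^{-1+\kappa}\cE_I$.
\end{lemma}

\begin{proof}
For $0<h_0\le1$ we have
\begin{equation}\label{eq:int1}
\int\sk(h)\min\{1,|h|/h_0\}\,dh\ls h_0^{-\alpha}.
\end{equation}
Next, use \eqref{eq:holder} and $|\hat h|\le|h|$, and split the integral at $|h|=\tau^{1+c}$ and $|h|=1$. Since $\alpha>\frac1{2k+1}$, this gives
\begin{equation}\label{eq:int2}
\int\sk(h)\|\Delta_hv\|_{L^\infty}\,dh\ls\tau^{c-(1+c)\alpha}\le\tau^{-1+c+2\delta},
\end{equation}
which bounds $F$.

For $\tau\p_sF$, use \eqref{eq:terms} with $|\gamma|=1$. If $j_0=0$, then $T_1$ is bounded by \eqref{eq:first} and \eqref{eq:grad}, and \eqref{eq:int2} applies. If $j_0=1$, then \eqref{eq:q} gives $|\tau\p_sV|\ls\tau^c$ and $|\nabla_y(\tau\p_sV)|\ls\tau^{-1}$, and \eqref{eq:int1} applies with $h_0=\tau^{1+c}$. This proves \eqref{eq:Fsup}.

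For the $L^2$ bound, \eqref{eq:grad} gives $|\nabla_yZ^j\phi|\ls_m G_j$. So each $|T_i|$ is bounded by an average of translates of $G_{j_i}+G_{j_i-1}$. If $j_0=0$, then $q\ge1$. Minkowski's inequality, \eqref{eq:prod} and \eqref{eq:int2} then give the bound $\tau^{-1+c+2\delta}\ell^{-1}\cE_I$.

If $j_0\ge1$, we have $|Z^{j_0}V|\le\ell G_{j_0-1}$ and $|\nabla_yZ^{j_0}V|\ls_m\tau^{-1}G_{j_0}$. Thus $|\Delta_hZ^{j_0}V|$ is bounded by $\ell\min\{1,|h|/(\tau\ell)\}$ times an average of translates of $G_{j_0}+G_{j_0-1}$. Now \eqref{eq:prod} and \eqref{eq:int1} give the bound $(\tau\ell)^{-\alpha}\cE_I$.

By \eqref{eq:exponents}, both bounds are at most $\tau^{-1+2\delta-\kappa}\cE_I\le\tau^{-1+\kappa}\cE_I$.
\end{proof}

\section{Estimates on $V$ and $\phi$}\label{sec:est}

\subsection{Equations for the top-order derivatives}

For $|\gamma|=m$, define
\[
\Phi_\gamma=\p^\gamma\phi,\qquad W_\gamma=\p^\gamma V-\frac{\p_1V}\mu\Phi_\gamma .
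\]
We call a function $f$ \emph{admissible} if, on every slab,
\[
\|f\|_I\le C_m(\ep+\tau^\kappa)\tau^{-1}\cE_I .
\]

\begin{lemma}\label{lem:comm}
With $W_\gamma$ regarded as a function of $(s,y)$,
\begin{align}
\p_s|_yW_\gamma+\cN_\ep'[v]W_\gamma&=-\gamma_0\frac{\p_s\mu}\mu\p^\gamma V+R_\gamma,\label{eq:W}\\
\p_s\Phi_\gamma-\ep\,\p_\nu\lambda\cdot\nabla'\Phi_\gamma&=\p_V\lambda\cdot\p^\gamma V+\mu R_\gamma',\label{eq:Phi}
\end{align}
where $\omega_\gamma R_\gamma$ and $\omega_\gamma R_\gamma'$ are admissible.
\end{lemma}

\begin{proof}
Let $\bG$ denote any finite sum of products as in \eqref{eq:prod}, with coefficients depending on $m$. Since $\ell\le\tau^\kappa$, any function bounded by $(\ep+\ell)\frac\ell\tau\bG$ is admissible.

\smallskip\noindent\emph{Step 1: the linear terms.}
Vary $(V,\phi)$ in a direction $(\dot V,\dot\phi)$. The corresponding variation of $v=V\circ X^{-1}$ is $W=\dot V-\mu^{-1}\dot\phi\,\p_1V$. Now $\mathcal G=\mu(\p_sv+\cN_\ep[v])\circ X$, and the expression in parentheses vanishes identically at our solution. Hence
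\[
\mathcal G'(V,\phi)(\dot V,\dot\phi)=\mu\big(\p_s|_yW+\cN_\ep'[v]W\big).
\]
Apply $\p^\gamma$ to the equation $\mathcal G=0$, using \eqref{eq:G} and \eqref{eq:F}. The terms in which all $m$ derivatives fall on a single occurrence of $V$ or $\phi$ add up to $\mathcal G'(V,\phi)(\p^\gamma V,\p^\gamma\phi)$. They give the left side of \eqref{eq:W}. We multiply each of the other terms by $\omega_\gamma/\mu$ and call the result a \emph{cross term}.

\smallskip\noindent\emph{Step 2: cross terms from the first bracket in \eqref{eq:G}.}
Those coming from $\mu F$ are admissible by Lemma~\ref{lem:nonlocal}. Those coming from $\ep\mu B'\cdot\nabla'V$ are bounded by $\ep\bG\le\ep\frac\ell\tau\bG$. Those coming from $\mu\p_sV$ are
\[
\binom\gamma\beta\,\frac1\tau\,\frac{Z^\beta\mu}\mu\,Z^{\gamma-\beta+e_0}V,\qquad0<\beta<\gamma .
\]
If $|\beta|\ge2$, this is admissible by \eqref{eq:gain}. If $\beta$ is a single spatial derivative, it is admissible by \eqref{eq:second}. The case $\beta=e_0$ gives the term displayed in \eqref{eq:W}.

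\smallskip\noindent\emph{Step 3: cross terms from the second bracket.}
The function $\p_s\phi$ enters this bracket linearly. In a cross term it therefore carries at most $m-1$ derivatives, and we replace it by $\lambda(Y)$. Every cross term then has the form
\[
\frac1{\mu\ell}H(Y)\,Z^{j_1}Y\cdots Z^{j_q}Y\,Z^{\beta+e_1}V,\qquad j_1+\dots+j_q+|\beta|=m,
\]
with $H$ smooth, $q\ge1$ and $1\le j_i\le m-1$. Note that $\ell^{-1}|Z^{\beta+e_1}V|\le G_{|\beta|}$. We distinguish four cases.
\begin{enumerate}
\item[(a)] Some factor is a derivative of $\nu$. By \eqref{eq:dict}, the term is bounded by $\ep\frac\ell\tau\bG$.
\item[(b)] All factors are derivatives of $V$, and $q\ge2$. The term is bounded by $\frac{\ell^2}\tau\bG$.
\item[(c)] There is one such factor $Z^{j_1}V$, and $j_1\ge2$. The term is admissible by \eqref{eq:gain}.
\item[(d)] There is one such factor, and $j_1=1$. The term is a multiple of $\frac1{\mu\ell}(\p_VA\cdot ZV)Z^{\beta+e_1}V$, with $|\beta|=m-1$.
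\end{enumerate}
Only (d) remains. Write $V=V^\parallel\be+V^\perp$ with $V^\perp\perp\be$. Differentiating \eqref{eq:Ae} in $V$ gives $(\p_VA)(Y)\be=O(|\nu|)=O(\ep)$. So the term in (d) is bounded by a multiple of
\[
\ep\tau^{-1}|Z^mV|+\mu^{-1}|Z^{\beta+e_1}V^\perp| .
\]
The first summand is admissible. For the second, note that the restriction of $A(Y)$ to $\be^\perp$ is injective, and so has a smooth left inverse. Also $A(Y)\be$ vanishes at $\nu=0$. Thus \eqref{eq:V} gives
\[
\p_1V^\perp=\big(\nu\cdot H_1(Y)\big)\p_1V^\parallel+\mu H_2(Y)\big(\p_sV+\ep B'\cdot\nabla'V+F\big)
\]
with $H_1$ and $H_2$ smooth. Apply $\ell\mu^{-1}Z^\beta$ to this identity. Each contribution of the first term contains $\nu$ or a derivative of $\nu$, and is bounded by $\ep\frac\ell\tau\bG$. The contributions of $\p_sV$ and $\nabla'V$ are bounded by $\frac{\ell^2}\tau\bG$. That of $F$ is admissible by Lemma~\ref{lem:nonlocal}, because $|\beta|=m-1$. This proves \eqref{eq:W}.

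\smallskip\noindent\emph{Step 4: the eikonal equation.}
Applying $\p^\gamma$ to \eqref{eq:phi} gives \eqref{eq:Phi}. Here $\omega_\gamma R_\gamma'$ is a sum of terms $\mu^{-1}H(Y)Z^{j_1}Y\cdots Z^{j_q}Y$ with $q\ge2$, $j_i\ge1$ and $\sum j_i=m$. These are bounded as in (a) and (b).
\end{proof}

\subsection{Top-order $L^2$ estimate}

Define
\[
E=\sum_{|\gamma|=m}\omega_\gamma^2\Big(\langle\cS W_\gamma,W_\gamma\rangle+m\|\mu^{-1}\Phi_\gamma\|^2\Big),\qquad E_0=\|V\|^2+\|\mu^{-1}\psi\|^2 .
\]
Since $\p_1V$ is bounded, we have
\begin{equation}\label{eq:equiv}
\p^\gamma V=W_\gamma+O(\mu^{-1}|\Phi_\gamma|),\qquad\cE_I^2\ls_m\int_I(E+E_0)\,ds .
\end{equation}

\begin{lemma}\label{lem:energy}
On $[s_0,s_1]$ we have $E+E_0\le C_\theta\tau^{-\Lambda}$, where $\Lambda=C\eta m+C_\eta\sqrt m$.
\end{lemma}

\begin{proof}
We begin with $E_0$. The function $\p_sv$ solves the linearized equation, and $\|\nabla_yv\|_{L^\infty}\ls\tau^{-1}$. Lemma~\ref{lem:lin} therefore bounds $\|\p_sv\|$, and hence $\|v\|$, by $C_\theta\tau^{-C_\eta}$. Next, \eqref{eq:phi} can be written as
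\[
\p_s\psi=b\cdot\nabla'\psi+O(|V|),\qquad b=\ep\int_0^1\p_\nu\lambda(V,\sigma\nu)\,d\sigma,
\]
and $\nabla b$ is bounded. The energy estimate in $L^2(dz)$, together with $\tau\ls\mu\ls1$, gives $E_0\le C_\theta\tau^{-C_\eta}$.

We turn to $E$. Take $\theta$ so small that $\theta^{\delta/4}\le\eta$. Recall that $\cS$ is multiplication by a positive matrix up to an error $O(\eta)$, and that $|\p_s\mu|/\mu\ls\tau^{-1}$. By \eqref{eq:mu} and \eqref{eq:equiv},
\[
-2\gamma_0\Big\langle\cS W_\gamma,\frac{\p_s\mu}\mu\p^\gamma V\Big\rangle\le2\gamma_0\frac{1+C\eta}\tau\langle\cS W_\gamma,W_\gamma\rangle+\frac{Cm}\tau\|W_\gamma\|\,\|\mu^{-1}\Phi_\gamma\| .
\]
On the other hand, \eqref{eq:close} gives
\[
\frac d{ds}\omega_\gamma^2\le-2\gamma_0\frac{1-C\eta}\tau\omega_\gamma^2 .
\]
The terms $\pm2\gamma_0/\tau$ in these two inequalities cancel.

For $\Phi_\gamma$, note that $\|\mu^{-1}\Phi_\gamma\|^2=\int\mu^{-1}\Phi_\gamma^2\,dz$. Multiply \eqref{eq:Phi} by $\mu^{-1}\Phi_\gamma$ and integrate by parts. Since $|\p_s\mu|+|\nabla\mu|\ls\mu/\tau$ and $\nabla Y$ is bounded,
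\[
\frac d{ds}\|\mu^{-1}\Phi_\gamma\|^2\le\frac C\tau\|\mu^{-1}\Phi_\gamma\|\big(\|\mu^{-1}\Phi_\gamma\|+\|W_\gamma\|\big)+2\|\mu^{-1}\Phi_\gamma\|\,\|R_\gamma'\| .
\]
The factor $m$ in the definition of $E$ is chosen so that the mixed terms obey
\[
m\|W_\gamma\|\,\|\mu^{-1}\Phi_\gamma\|\le\sqrt m\big(\|W_\gamma\|^2+m\|\mu^{-1}\Phi_\gamma\|^2\big).
\]
Combining these estimates with Lemma~\ref{lem:lin}, applied to \eqref{eq:W}, we find
\[
\frac{dE}{ds}\le\frac{\Lambda'}\tau E+C_mE^{1/2}\sum_{|\gamma|=m}\omega_\gamma\big(\|R_\gamma\|+\|R_\gamma'\|\big),\qquad\Lambda'=C\eta m+C_\eta\sqrt m .
\]

Enlarge $C_\eta$ so that $\tau^{\Lambda'}E_0\le C_\theta$, and put $\tilde E=\tau^{\Lambda'}E$. For $s\le s_0+\theta/4$ we have $\tilde E\le C_\theta$ by Lemma~\ref{lem:layer}. For larger $s$, partition $[s_0,s]\times\R^d$ into slabs. On each of them use the Cauchy--Schwarz inequality, Lemma~\ref{lem:comm} and \eqref{eq:equiv}. This gives
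\[
\tilde E(s)\le C_\theta+C_m\int_{s_0}^s\frac{\ep+\tau^\kappa}\tau\big(\tilde E+C_\theta\big)\,ds' .
\]
By Gr\"onwall's inequality, $\tilde E\le C_\theta\tau^{-C_m\ep}$. Choose $\ep_0$ so that $C_m\ep\le1$, and set $\Lambda=\Lambda'+1$.
\end{proof}

\subsection{Pointwise estimate on the time derivatives}

\begin{lemma}\label{lem:point}
On $[s_0,s_1]$ we have $|\p_sV|+|\p_s^2\phi|\le o(1)\,\tau^{-1+c+2\delta}$.
\end{lemma}

\begin{proof}
Put $\Theta=\p_sV$, $f=\ep B'\cdot\nabla'V+F$ and $\varpi=\ep^{1-\alpha}\tau^{-1+c+2\delta}$. Since $c+2\delta<1$, the function $\varpi$ is increasing in $s$. By \eqref{eq:close}, \eqref{eq:q} and \eqref{eq:Fsup},
\[
\ep+|f|+\tau|\p_sf|\ls\varpi .
\]
By (H1), the matrix $A(Y)$ is diagonalizable with smooth spectral projections $\Pi_0,\Pi_1,\dots$. Its eigenvalues are $d_0=0$ and real numbers $d_j$ with $|d_j|\simeq1$. Equation \eqref{eq:V} gives $\Pi_0\Theta=-\Pi_0f=O(\varpi)$.

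For the other components, differentiate \eqref{eq:V} in $s$:
\[
\mu\p_s\Theta+A\p_1\Theta=-\mu\p_sf-(\p_s\mu)(\Theta+f)-(\p_sA)\p_1V .
\]
We have $|\p_s\mu|+|\p_1Y|\ls1$ and $|\p_sY|\ls|\Theta|+\ep\ls\tau^{-1+c}$. Applying $\Pi_j$ and commuting it with the derivatives, we obtain
\begin{equation}\label{eq:cross}
\Big|\Big(\p_s+\frac{d_j}\mu\p_1\Big)\Pi_j\Theta\Big|\ls\Big(\frac1\mu+\tau^{-1+c}\Big)(|\Theta|+\varpi)+\frac\varpi\tau .
\end{equation}

Let $j\ge1$, and follow an integral curve of this vector field back to time $s_0$. Along the curve $z_1$ is monotone, and it sweeps out an interval of length $L\simeq\int\mu^{-1}ds$. By \eqref{eq:mu},
\[
\min\{L,1\}^{2k+1}\ls\int\min\{|z_1|,1\}^{2k}\,|dz_1|\ls\int\mu\,|dz_1|\ls s_1-s_0\ls\theta .
\]
Hence $\int(\mu^{-1}+\tau^{-1+c})\,ds\ls\theta^{1/(2k+1)}$ along the curve.

Let $M(s)$ be the supremum of $|\Theta|$ over $[s_0,s]\times\R^d$. Integrating \eqref{eq:cross} and summing over $j$ gives
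\[
M(s)\ls M(s_0)+\theta^{\frac1{2k+1}}M(s)+\varpi(s).
\]
We have $M(s_0)=o(1)$ by Lemma~\ref{lem:layer}, and the middle term can be absorbed for small $\theta$. This bounds $\p_sV$. Finally, \eqref{eq:phi} gives $|\p_s^2\phi|\ls|\p_sY|\ls|\Theta|+\ep$.
\end{proof}

\subsection{Proof of the main bootstrap lemma}

\begin{proof}[Proof of Lemma~\ref{lem:boot}]
Let $m'=m-d-3$. Choose first $\eta$ small and then $m$ large, so that
\begin{equation}\label{eq:choice}
\frac{(2k+1)(\Lambda+d+3)}{m'}\le\delta .
\end{equation}
This is possible because the constant $C$ in $\Lambda=C\eta m+C_\eta\sqrt m$ depends on neither $\eta$ nor $m$.

Put $f=(\p_sV,\p_s^2\psi)$, and note that $\p_s^2\psi=\p_s^2\phi$. Let $Q$ be a box as in Lemma~\ref{lem:prod}. Its measure is $\gtrsim\tau^2\ell^d$, while $\cE_I^2\le C_\theta\tau^{1-\Lambda}$ by Lemma~\ref{lem:energy}. The Sobolev inequality on the rescaled box gives
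\[
\sum_{j\le m'}\|Z^jf\|_{L^\infty(Q)}\le C_\theta\tau^{-\Lambda-d-3}.
\]
Interpolate between this estimate and Lemma~\ref{lem:point}. For $j\le2k+1$, \eqref{eq:choice} yields
\[
\|Z^jf\|_{L^\infty(Q)}\le C_\theta\big(o(1)\tau^{-1+c+2\delta}\big)^{1-j/m'}\tau^{-(\Lambda+d+3)j/m'}\le o(1)\,\tau^{-1+c+\delta}.
\]
For small $\ep_0$ this improves \eqref{B} by the required factor.
\end{proof}

\section{Control of the unstable coefficients}\label{sec:shoot}

We first show that a solution can leave the region \eqref{T} only transversally.

\begin{lemma}\label{lem:out}
Under the hypotheses of Lemma~\ref{lem:boot}, if $|w_\beta(s_1)|=1$, then $\frac d{ds}|w_\beta|>0$ at $s_1$.
\end{lemma}

\begin{proof}
Estimate \eqref{eq:once} with $j=|\beta|+1$ gives $|\p_s\p^\beta\mu|\ls\tau^{p_\beta-1+\delta/4}$. Therefore
\[
\tau\dot w_\beta=-p_\beta\dot\tau\,w_\beta+O(\theta^{\delta/4}).
\]
Since $-p_\beta\dot\tau\ge c/2$, the claim holds for small $\theta$.
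\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shoot}]
By Lemma~\ref{lem:layer}, \eqref{B} holds strictly at $s_0$. By Lemma~\ref{lem:boot}, it then holds for as long as the solution exists and satisfies \eqref{T}.

Suppose that \eqref{T} holds on an interval on which $\tau$ is bounded below. Lemma~\ref{lem:geom} then bounds $\nabla_yv$, $\nabla^2\phi$ and $\mu^{-1}$, and keeps $Y$ in a compact subset of its domain. So $v$ continues by the local theory, and $\phi$ continues by the method of characteristics. Since $\dot\tau\le-\frac12$, there are two possibilities for each $a\in\cA$. Either the conclusion of the lemma holds, or there is a first time $s_e(a)\ge s_0$, with $\tau>0$, at which $\max_\beta|w_\beta|\ge1$.

Assume that the second possibility occurs for every $a$. We claim that $s_e$ is continuous. If $\max|w_\beta(s_0)|>1$, then $s_e=s_0$ for all nearby parameters. Otherwise $\max|w_\beta|<1$ on $[s_0,s_e)$, while Lemma~\ref{lem:out} gives $\max|w_\beta|>1$ immediately after $s_e$. The claim then follows from continuous dependence on the data.

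Thus $a\mapsto(w_\beta(s_e(a)))_\beta$ is a continuous map on the box $\cA$, and it never vanishes. On the faces $a_\beta=\pm2\theta^{p_\beta}$, \eqref{eq:ini} shows that $s_e=s_0$ and $\pm w_\beta(s_0)>1$. The Poincar\'e--Miranda theorem states that a continuous map on a box has a zero if each of its components takes opposite signs on the corresponding pair of faces. This is a contradiction.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AS} L.~Abbrescia and J.~Speck. The emergence of the Cauchy horizon from the crease for 3D compressible Euler flow. arXiv:2609.03101.

\bibitem{ADV} N.~Alibaud, J.~Droniou, and J.~Vovelle. Occurrence and non-appearance of shocks in fractal Burgers equations. \emph{J. Hyperbolic Differ. Equ.} 4 (2007).

\bibitem{Al89} S.~Alinhac. Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels. \emph{Comm. Partial Differential Equations} 14 (1989).

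\bibitem{Al99} S.~Alinhac. Blowup of small data solutions for a quasilinear wave equation in two space dimensions. \emph{Ann. of Math.} 149 (1999).

\bibitem{ACG} J.~Anderson, S.~Chaturvedi, and C.~Graham. Shock formation in 1D conservation laws I: Inviscid structure. arXiv:2506.17148.

\bibitem{Bar} J.~B\"arlin. Formation of singularities in solutions to nonlinear hyperbolic systems with general sources. arXiv:2204.12101.

\bibitem{BNR} E.~Botelho, K.~T. Nguyen, and M.~Roy. Wave breaking for perturbed Burgers equations. arXiv:2605.17134.

\bibitem{BI} T.~Buckmaster and S.~Iyer. Formation of unstable shocks for 2D isentropic compressible Euler. arXiv:2007.15519.

\bibitem{BSV} T.~Buckmaster, S.~Shkoller, and V.~Vicol. Formation of point shocks for 3D compressible Euler. arXiv:1912.04429.

\bibitem{CMP} K.~R. Chickering, R.~C. Moreno-Vasquez, and G.~Pandya. Asymptotically self-similar shock formation for 1D fractal Burgers equation. arXiv:2105.15128.

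\bibitem{CJ} Y.-P. Choi and I.-J. Jeong. On well-posedness and singularity formation for the Euler--Riesz system. \emph{J. Differential Equations} 306 (2022).

\bibitem{Ch} D.~Christodoulou. \emph{The formation of shocks in 3-dimensional fluids}. EMS, Z\"urich, 2007.

\bibitem{CGM} C.~Collot, T.-E. Ghoul, and N.~Masmoudi. Singularity formation for Burgers equation with transverse viscosity. arXiv:1803.07826.

\bibitem{CMM} R.~C\^ote, Y.~Martel, and F.~Merle. Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations. \emph{Rev. Mat. Iberoam.} 27 (2011).

\bibitem{DKRT} T.~Do, A.~Kiselev, L.~Ryzhik, and C.~Tan. Global regularity for the fractional Euler alignment system. \emph{Arch. Ration. Mech. Anal.} 228 (2018).

\bibitem{DDL} H.~Dong, D.~Du, and D.~Li. Finite time singularities and global well-posedness for fractal Burgers equations. \emph{Indiana Univ. Math. J.} 58 (2009).

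\bibitem{Hur} V.~M. Hur. Wave breaking in the Whitham equation. \emph{Adv. Math.} 317 (2017).

\bibitem{John} F.~John. Formation of singularities in one-dimensional nonlinear wave propagation. \emph{Comm. Pure Appl. Math.} 27 (1974).

\bibitem{KKS} Y.~Kim, B.~Kwon, and W.~Shim. Self-similar cusp formation in a large class of nonlocal transport equations. arXiv:2611.15174.

\bibitem{KNS} A.~Kiselev, F.~Nazarov, and R.~Shterenberg. Blow up and regularity for fractal Burgers equation. \emph{Dyn. Partial Differ. Equ.} 5 (2008).

\bibitem{KWYY} S.~Klainerman, Q.~Wang, S.~Yang, and P.~Yu. Inevitable shock formation for 3-D compressible Euler flows. arXiv:2608.09843.

\bibitem{LLY} C.~Liang, Z.~Luo, and Z.~Yin. Global regularity and sharp decay to the 2D hypo-viscous compressible Navier--Stokes equations. arXiv:2601.06889.

\bibitem{LS} J.~Luk and J.~Speck. Shock formation in solutions to the 2D compressible Euler equations in the presence of non-zero vorticity. \emph{Invent. Math.} 214 (2018).

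\bibitem{Maj} A.~Majda. \emph{Compressible fluid flow and systems of conservation laws in several space variables}. Springer, 1984.

\bibitem{MR} N.~Masmoudi and F.~Rousset. Uniform regularity and vanishing viscosity limit for the free surface Navier--Stokes equations. \emph{Arch. Ration. Mech. Anal.} 223 (2017).

\bibitem{MRRS} F.~Merle, P.~Rapha\"el, I.~Rodnianski, and J.~Szeftel. On the implosion of a three dimensional compressible fluid. arXiv:1912.11009.

\bibitem{NSV} I.~Neal, S.~Shkoller, and V.~Vicol. Gradient catastrophes and an infinite hierarchy of H\"older cusp-singularities for 1D Euler. arXiv:2412.21040.

\bibitem{OP} S.-J. Oh and F.~Pasqualotto. Gradient blow-up for dispersive and dissipative perturbations of the Burgers equation. arXiv:2107.07172.

\bibitem{QZ} Y.~Qiu and L.~Zhao. Shock formation of 3D Euler--Poisson system for electron fluid with steady ion background. Preprint, 2021.

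\bibitem{SHLW} J.~Speck, G.~Holzegel, J.~Luk, and W.~Wong. Stable shock formation for nearly simple outgoing plane symmetric waves. \emph{Ann. PDE} 2 (2016).

\bibitem{Yang} R.~Yang. Shock formation for the Burgers--Hilbert equation. arXiv:2006.05568.

\end{thebibliography}
\end{document}
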